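\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\sfs{\mathsf{s}}
\def\sfy{\mathsf{y}}
\def\ep{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Everywhere blow-up for quasilinear parabolic systems]{Everywhere blow-up of smooth solutions to quasilinear parabolic systems with variational structure}
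\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge4$ we construct a quadratic functional with smooth, uniformly elliptic coefficients and a bounded smooth solution of its gradient flow which, at its first singular time, becomes discontinuous at every point. The gradient has no higher integrability near any of these points. We also show that the small energy estimate fails for smooth critical points of such functionals, and that weak limits of smooth flows with bounded energy need not be solutions.
\end{abstract}

\maketitle

\section{Introduction}

We study how smooth solutions of the quasilinear divergence form parabolic system
\begin{equation}\label{flow}
u^i_t-D_\alpha\big(A^{\alpha\beta}_{ij}(x,u)D_\beta u^j\big)
=-\tfrac12\,\partial_{u^i}A^{\alpha\beta}_{jl}(x,u)\,D_\alpha u^jD_\beta u^l
\quad\text{in }(0,T)\times\bT^d
\end{equation}
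can lose their regularity. Here $u$ takes values in $\bR^n$, and the coefficients are smooth, symmetric, bounded and uniformly elliptic. The system is the $L_2$ gradient flow of the energy
\begin{equation}\label{energy}
\frac12\int A^{\alpha\beta}_{ij}(x,u)\,D_\alpha u^iD_\beta u^j\,dx .
\end{equation}
Its right-hand side has {\em quadratic growth} in $Du$, whereas the {\em controlled growth conditions} allow only the power $(d+4)/(d+2)$.

Our main result is that for $d\ge4$ there is no partial regularity at the first singular time. A bounded smooth solution of \eqref{flow} can blow up at all points of $\bT^d$ at once.

We recall what is known. Under controlled growth, Dong and Kim \cite{DK} proved reverse H\"older inequalities up to the boundary for elliptic and parabolic equations and systems. For equations with small BMO coefficients they deduced global H\"older continuity. Under quadratic growth, higher integrability and partial regularity hold for parabolic systems if the solution is small in $L_\infty$; see Giaquinta and Struwe \cite{GiaStr}. A basic question is whether variational structure can replace this smallness condition.

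In three important cases it can. First, minimizers of \eqref{energy} have higher integrability and are smooth outside a closed set of dimension less than $d-2$, by Giaquinta and Giusti \cite{GG}. Second, for $d=2$ Arkhipova \cite{Ark98} constructed global solutions of variational parabolic systems with finitely many singular points. Third, for harmonic maps there is a theory in all dimensions, due to Schoen \cite{Schoen}, Struwe \cite{Struwe}, Chen and Struwe \cite{CS}, and Cheng \cite{Cheng}. It includes the following facts.
\begin{enumerate}
\item[(a)] Smooth solutions with small scaled energy satisfy a gradient estimate.
\item[(b)] At the first singular time the singular set has finite $(d-2)$-dimensional Hausdorff measure.
\item[(c)] Weak limits of smooth flows with bounded energy are weak solutions.
\end{enumerate}
These facts rest on monotonicity formulas. The lack of such formulas for anisotropic energies is a familiar obstacle, for instance for liquid crystals \cite{LW}. For variational parabolic systems with $d>2$, Arkhipova \cite{Ark02} gave a continuation criterion in terms of normalized local energies, together with a Hausdorff measure estimate for a singular set at the blow-up time; compare Remark \ref{rem-conc}. We show that (a), (b) and (c) are all false for the class \eqref{energy} when $d\ge4$.

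The earlier counterexamples known to us are of two kinds. Star\'a, John and Mal\'y \cite{SJM} and Mooney \cite{Mooney} found smooth solutions of quasilinear parabolic systems which develop a point discontinuity. Everywhere irregular {\em weak} solutions were constructed by Rivi\`ere \cite{Riviere} for harmonic maps, and by M\"uller, Rieger and \v Sver\'ak \cite{MRS} and Guo, Kim and Yan \cite{GKY} for quasiconvex and polyconvex flows. Those constructions exploit the non-uniqueness of weak solutions. Here the integrand is uniformly convex in $Du$, there is no forcing term, and the solution is the classical one.

The proof starts from a stationary solution $\Phi(\omega x')e^{i\omega x^4}$, $x'\in\bR^3$, with $\Phi$ exponentially decaying. We call it a line. Its energy per unit length is proportional to $1/\omega$. The Pohozaev identity excludes such solutions for isotropic energies. They are made possible by a term coupling $D_4u$ with the other derivatives, which acts like the Dzyaloshinskii--Moriya term for chiral skyrmions \cite{Melcher}. One line of frequency $\omega$ has the same energy as two lines of frequency $2\omega$, and we arrange that these two states are joined by a path of stationary solutions. Small perturbations of the coefficients then make each line split and make the two new lines drift apart. After $m$ steps there are $2^m$ evenly distributed lines. The perturbations decay exponentially in $m$, while the $m$th step takes time $m^{-2}$. Hence the coefficients remain smooth.

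Several ideas come from other work. Choosing the solution first and expressing the coefficients through its values goes back to Giusti and Miranda \cite{GM}. The reduction of such an inverse problem to conservation laws is in the spirit of Tao \cite{Tao}. Passing to ever higher frequencies with rapidly decaying errors is familiar from Pli\'s \cite{Plis}. The failure of (c) is an instance of the strange term of Cioranescu and Murat \cite{CM}.

Section \ref{sec-not} contains notation, and Section \ref{sec-main} the statements. In Section \ref{sec-ell} we construct the stationary lines and prove the elliptic result. In Section \ref{sec-par} we set them in motion. The blow-up theorem is proved in Section \ref{sec-proof}, and weak limits are treated in Section \ref{sec-weak}.

\section{Notation and definitions}\label{sec-not}

Let $\bT^d=(\bR/2\pi\bZ)^d$ and $Q_r(t,x)=(t-r^2,t)\times B_r(x)$. For $d=4$ we write $x=(x',x^4)$ and $D'=(D_1,D_2,D_3)$. Repeated indices $\alpha,\beta,i,j,l$ are summed. We identify $\bC$ with $\bR^2$, and a dot always denotes the real inner product. The letter $N$ stands for constants which do not depend on the parameters $\ep$, $m$ and $m_0$ introduced later.

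An {\em integrand} is a smooth function
$$
F(x,u,p)=\tfrac12A^{\alpha\beta}_{ij}(x,u)p^i_\alpha p^j_\beta,\qquad A^{\alpha\beta}_{ij}=A^{\beta\alpha}_{ji}.
$$
For any first order Lagrangian $F$ we denote its Euler--Lagrange expression by
$$
\cE_F[u]=F_u(x,u,Du)-D_\alpha\big(F_{p_\alpha}(x,u,Du)\big).
$$
Thus \eqref{flow} reads $u_t+\cE_F[u]=0$.

We fix even functions $c,\eta\in C_0^\infty(B_1)$ on $\bR^3$ such that $c\ge0$, $\int c=1$, $0\le\eta\le1$, and $\eta=1$ on $B_{1/2}$.

\section{Main results}\label{sec-main}

All our integrands satisfy the following condition.

\begin{assumption}\label{ass}
There is $\mu\in(0,1]$ such that $\mu|p|^2\le 2F(x,u,p)\le\mu^{-1}|p|^2$ for all $x,u,p$. Moreover, $2F(x,u,p)=|p|^2$ for all sufficiently large $|u|$.
\end{assumption}

We begin with the elliptic result.

\begin{theorem}[Failure of the small energy estimate]\label{thm1}
Let $d\ge4$. There exist $n$, an integrand $F(u,p)$ satisfying Assumption \ref{ass}, and uniformly bounded maps $u_m\in C^\infty(\bR^d;\bR^n)$ such that $\cE_F[u_m]=0$ and
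$$
\lim_{m\to\infty}\int_{B_1}|Du_m|^2\,dx=0,\qquad \osc_{B_{4/m}}u_m\ge1 .
$$
\end{theorem}

The next theorem is the main result.

\begin{theorem}[Everywhere blow-up]\label{thm2}
Let $d\ge4$. There exist $n$, an integrand $F(x,u,p)$ on $\bT^d$ satisfying Assumption \ref{ass}, a time $T\in(0,1]$, and a bounded solution $u\in C^\infty([0,T)\times\bT^d;\bR^n)$ of \eqref{flow} with the following property. For every $x_0\in\bT^d$, $r\in(0,\sqrt T)$ and $q>2$,
\begin{equation}\label{blow}
\osc_{Q_r(T,x_0)}u\ge1,\qquad \int_{Q_r(T,x_0)}|Du|^q\,dx\,dt=\infty .
\end{equation}
Moreover, with $N$ independent of $x_0$ and $r$,
\begin{equation}\label{noconc}
\limsup_{t\uparrow T}\int_{B_r(x_0)}|Du(t,x)|^2\,dx\le Nr^d .
\end{equation}
\end{theorem}

\begin{remark}\label{rem-conc}
By \eqref{noconc}, the quantity $\limsup_{t\uparrow T}r^{2-d}\int_{B_r(x_0)}|Du|^2$ tends to zero with $r$ at every point. So the set where energy concentrates at time $T$ is empty, although every point is singular. Measure estimates for concentration sets therefore say nothing about the set of discontinuities.
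\end{remark}

\begin{theorem}[Failure of weak compactness]\label{thm3}
Let $d\ge4$. There exist $n$, an integrand $F(x,u,p)$ on $\bT^d$ satisfying Assumption \ref{ass}, and solutions $u_m\in C^\infty([0,1]\times\bT^d;\bR^n)$ of \eqref{flow} with
$$
\sup_m\sup_{t\in[0,1]}\big(\|u_m\|_{L_\infty}+\|\partial_tu_m\|_{L_\infty}+\|Du_m\|_{L_2}\big)<\infty
$$
which converge in $L_2$ to a smooth map that does not solve \eqref{flow}.
\end{theorem}

The construction needs three directions transversal to a line, and it gives nothing for $d=3$. The number of components is large ($n=656$ in Theorem \ref{thm2}), and we do not claim that the blow-up is stable.

\begin{remark}\label{rem-red}
It suffices to prove the theorems for $d=4$. For $d>4$, add $\frac12\sum_{\alpha>4}|p_\alpha|^2$ to $F$ and keep the same maps. It also suffices to find an integrand which is defined for $u$ near a compact set $K$ containing the values of all the maps involved, and is positive definite for $u\in K$. Indeed, we may then replace $F$ by $\chi(u)F+\frac12(1-\chi(u))|p|^2$, where the cut-off function $\chi$ equals $1$ near $K$ and is supported sufficiently close to $K$.
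\end{remark}

\section{Stationary lines: Elliptic case}\label{sec-ell}

\subsection{Reduction to three variables}
The unknown is $w=(w_1,\dots,w_5)$. Each $w_k$ takes values in $\bC^8$ and is called a {\em group}. Let $E=(\bR^8)^5$. Products and quotients of elements of $E$ are taken componentwise, and $\ip{\cdot}$ denotes the sum of the components. For $S\subset\{1,\dots,5\}$, let $E_S$ be the subspace corresponding to the groups in $S$. We write $E^+$ and $E_S^+$ for the closed positive orthants. Set
$$
\rho=\rho(w)=(|w_k^i|^2)_{k,i}\in E^+,\qquad J_k=\operatorname{Im}\big(\overline{w_k^i}\,D_4w_k^i\big).
$$

A {\em form} is a function $G(x',\rho,P,J)$ on $\bT^3\times E^+\times E^3\times\bR^5$ which is a quadratic form in $(P,J)$, with coefficients that are smooth and bounded together with all their derivatives. It defines the integrand
$$
F_G=\tfrac12|Dw|^2+G(x',\rho,D'\rho,J).
$$
Given positive numbers $\kappa=(\kappa_k)$, put
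$$
G^\kappa(x',\rho,P)=G\big(x',\rho,P,(\kappa_k\ip{\rho_k})_k\big).
$$

Suppose that $w_k=\phi_k(y)e^{i\omega\kappa_kx^4}$, where $y=\omega(x'-X)$ and $\phi$ takes values in $E$. Then
\begin{equation}\label{red}
\cE_{F_G}[w]_k=\omega^2e^{i\omega\kappa_kx^4}\big((\kappa^2-\Delta_y)\phi+2\phi\,\cE_{G^\kappa}[\phi^2]\big)_k .
\end{equation}
Here $\cE_{G^\kappa}$ is the Euler--Lagrange expression, in the variable $y$, of $G^\kappa(X+y/\omega,\rho,D_y\rho)$. To see \eqref{red}, consider a compactly supported variation $\delta w$. The derivatives of $G$ along $w$ do not depend on $x^4$. For any function $a(x')$, integration by parts gives
$$
\int a\,\delta J_k=2\int a\operatorname{Im}\big(\overline{\delta w^i_k}\,D_4w^i_k\big)=\omega\kappa_k\int a\,\ip{\delta\rho_k}.
$$
Thus the first variation of $\int G$ is $\omega^2\int\cE_{G^\kappa}[\phi^2]\cdot\delta\rho$. This yields \eqref{red}.

We now choose the profile of a line. Let $\varphi>0$ be smooth on $\bR^3$, with $\varphi(0)=1$ and $\varphi=e^{-|y|}/|y|$ for $|y|\ge1$. Let $\zeta\ge 0$ be smooth and positive exactly on $B_2$. The bounded map $h=(D\log\varphi,\zeta,\zeta y)$ from $\bR^3$ to $\bR^7$ is an injective immersion. Indeed, $(\zeta,\zeta y)$ determines $y$ in $B_2$, while outside $B_2$ we have $\zeta=0$ and $D\log\varphi=-(1+|y|^{-1})y/|y|$. For a small fixed $\delta_0>0$ set
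$$
\Phi=\varphi\,(1,1+\delta_0h^1,\dots,1+\delta_0h^7).
$$
The components of $\Phi$ are positive Schwartz functions, and $(1-\Delta)\Phi$ has compact support. The ratios of the components define an injective immersion of $\bR^3$.

We shall use five {\em transitions} $S_-\to S_+$ between sets of groups:
$$
1\to23,\qquad 2\to4,\qquad 3\to5,\qquad 4\to1,\qquad 5\to1 .
$$
In the first one we take $(\kappa_1,\kappa_2,\kappa_3)=(1,2,2)$. In the others all $\kappa_k=1$. In every case
\begin{equation}\label{neutral}
\sum_{k\in S_-}\kappa_k^{-1}=\sum_{k\in S_+}\kappa_k^{-1}=1 .
\end{equation}
For a given transition let $S=S_-\cup S_+$. Subscripts $\pm$ denote the parts in $E_{S_\pm}$ of a vector in $E_S$. Put
$$
\Phi_S=\Phi_-+\Phi_+=(\Phi(\kappa_ky))_{k\in S},\qquad
\bar\rho(s,y)=(1-s)\Phi_-^2+s\Phi_+^2,\quad s\in[0,1].
$$
We say that an $E_S$-valued function $W$ {\em vanishes at the ends} if $W_-|_{s=0}=0$ and $W_+|_{s=1}=0$.

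A {\em family} is either one of the five transitions or one of the five single groups. For a single group $k$ we use the same notation with $S=S_-=\{k\}$, $S_+=\emptyset$, $\kappa_k=1$ and $s=0$. In that case all conditions involving the ends or derivatives in $s$ are omitted.

A form {\em belongs to} a family if it depends only on $x'$ and the variables of the groups in $S$. For a transition we require in addition that it vanish whenever $(\rho_k,P_k,J_k)=0$ for all $k\in S_-$ or for all $k\in S_+$.

\begin{remark}\label{rem-dec}
Let $G$ be a sum of ten forms, one belonging to each family. Suppose that only the groups in a set $S'$ are nonzero. By \eqref{red}, the equations of the other groups hold trivially. The only summands entering the remaining equations, or the quadratic form $F_G(x,w,\cdot)$, are those of the groups in $S'$ and those of the transitions for which both $S_-$ and $S_+$ meet $S'$.

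In particular, no transition enters for $S'=\{2,3\}$. If $S'$ is the set $S$ of a transition, no other transition enters. For $S'=\{2,3,4,5\}$ the system splits into independent systems for $(w_2,w_4)$ and $(w_3,w_5)$.
\end{remark}

\subsection{Prescribing the Euler--Lagrange expression}
Fix a family. For a form $G$ which is independent of $x'$ and involves only the groups in $S$, define the functions of $(s,y)$
$$
\cV(G)=G^\kappa(\bar\rho,D_y\bar\rho),\qquad \cW(G)=\cE_{G^\kappa}[\bar\rho(s,\cdot)].
$$
Let $V$ and $W$ be smooth functions of $(s,y)$ with values in $\bR$ and $E_S$ which vanish for large $|y|$. We call the pair $(V,W)$ {\em balanced} if
\begin{equation}\label{bal}
\int W\cdot D_\alpha\bar\rho\,dy=0\quad(\alpha=1,2,3),\qquad
\int W\cdot\partial_s\bar\rho\,dy=\partial_s\int V\,dy .
\end{equation}
If $G$ vanishes near $\rho=0$, then $(\cV(G),\cW(G))$ is balanced. This follows by differentiating $\int \cV(G)\,dy$ along translations and in $s$. The converse is our main tool.

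\begin{lemma}\label{lem-real}
Let $(V,W)$ be balanced. In the case of a transition, assume that $V=0$ for $s=0,1$ and that $W$ vanishes at the ends. Then there is a form $H$ which belongs to the family, is independent of $x'$, vanishes near $\rho=0$, and satisfies
$$
\cV(H)=V,\qquad \cW(H)=W .
$$
For pairs supported in a fixed ball, the neighborhood of $\rho=0$ can be taken fixed, and $H$ depends linearly and continuously on $(V,W)$ in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
At least one group of $\bar\rho(s,y)$ is nonzero. The ratios of its components determine $y$, and then $s$ is determined as well. The same argument applies to the differential, so $\bar\rho$ is an injective immersion. It tends to $0$ as $|y|\to\infty$, and is therefore a proper embedding into $E_S\setminus\{0\}$. Hence there is a smooth map $\sfy:E_S\setminus\{0\}\to\bR^3$ with $\sfy(\bar\rho(s,y))=y$. For a transition, define on $E_S^+\setminus\{0\}$
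$$
\sfs=\frac{a_+}{a_-+a_+},\qquad a_\pm=\frac{\ip{\rho_\pm}}{|\Phi_\pm(\sfy(\rho))|^2}.
$$
Then $0\le\sfs\le1$ and $\sfs(\bar\rho(s,y))=s$. Also $\sfs=0$ on $E^+_{S_-}$ and $\sfs=1$ on $E^+_{S_+}$. For a single group put $\sfs=0$.

Let $B$ be an open ball containing the supports of $V$ and $W$ in $y$. Bogovski\u\i's operator is a linear right inverse of the divergence. It maps functions in $C_0^\infty(B)$ with zero integral to vector fields in $C_0^\infty(B)$, with bounds in all Sobolev norms \cite[Section III.3]{Galdi}. By \eqref{bal} it gives smooth $b_\beta(s,y)$ and $M_{\alpha\beta}(s,y)$, supported in $B$, such that
\begin{equation}\label{diveq}
D_\beta b_\beta=\partial_sV-W\cdot\partial_s\bar\rho,\qquad
D_\beta M_{\alpha\beta}=D_\alpha V-W\cdot D_\alpha\bar\rho .
\end{equation}
For a single group take $b=0$. Choose a nonnegative $\chi\in C_0^\infty(E_S\setminus\{0\})$ which equals $1$ near $\{\bar\rho(s,y):y\in\bar B\}$. Set
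$$
L(\rho,P)=\chi(\rho)\Big(V+W\cdot(\rho-\bar\rho)+b_\beta\,d\sfs(P_\beta)
+M_{\alpha\beta}\big(d\sfy^\alpha(P_\beta)-\delta_{\alpha\beta}\big)\Big).
$$
Here $V,W,\bar\rho,b,M$ are evaluated at $(\sfs(\rho),\sfy(\rho))$, and the differentials are taken at $\rho$.

If $y\notin\bar B$, then $L$ vanishes identically for $\rho$ near $\bar\rho(s,y)$. If $y\in\bar B$, then $\chi=1$ there. Along $\bar\rho(s,\cdot)$ the factors multiplying $W$, $b$ and $M$ vanish. Thus the value of $L$ is $V$, and its first variation is the integral of
$$
\partial_sV\,\delta\sfs+D_\alpha V\,\delta\sfy^\alpha
+W\cdot(\delta\rho-\partial_s\bar\rho\,\delta\sfs-D_\alpha\bar\rho\,\delta\sfy^\alpha)
+b_\beta D_\beta\delta\sfs+M_{\alpha\beta}D_\beta\delta\sfy^\alpha .
$$
By \eqref{diveq} this integral equals $\int W\cdot\delta\rho$. Hence $\cE_L[\bar\rho(s,\cdot)]=W$. For a transition, this is first obtained for $0<s<1$ and then extends by continuity.

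Next consider a transition and let $\rho,P_\beta\in E_{S_-}$. Then $\sfs=0$ and $d\sfs(P_\beta)=0$. At $s=0$ we have $V=0$ and $W\perp E_{S_-}$, so that $M=0$ too. Hence $L(\rho,P)=0$. The same argument applies to $E_{S_+}$.

Finally, $L$ is affine in $P$, so we may define the form
\begin{equation}\label{Theta}
H=\Theta^2L(\rho,P/\Theta),\qquad
\Theta=\frac{\sum_{k\in S}J_k}{\sum_{k\in S}\kappa_k\ip{\rho_k}} .
\end{equation}
Then $H^\kappa=L$, and $H$ has all the required properties.
\end{proof}

For each family, the closure of the range of $\bar\rho$ is a compact set containing $0$. We denote it by $\cK_k$ or $\cK_{S_-\to S_+}$, and set
$$
\cK=\cK_{1\to23}\cup(\cK_{2\to4}+\cK_{3\to5})\cup\cK_{4\to1}\cup\cK_{5\to1}.
$$

\begin{proposition}\label{prop-base}
There is a form $G^0$, independent of $x'$, with the following properties. It is the sum of ten forms, one belonging to each family and vanishing near the origin of the corresponding $E_S^+$. For each family, the restriction of $G^0$ to the groups in $S$ satisfies
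\begin{equation}\label{static}
\cV(G^0)=0,\qquad(\kappa^2-\Delta)\Phi_S+2\Phi_S\,\cW(G^0)=0 .
\end{equation}
The integrand $F_{G^0}$ is positive definite at every $w$ with $\rho(w)\in\cK$.
\end{proposition}

By \eqref{red}, for a transition this means that all the profiles $\sqrt{1-s}\,\Phi_-+\sqrt s\,\Phi_+$ give stationary solutions.

\begin{proof}
Let $W^*=-(\kappa^2-\Delta)\Phi_S/(2\Phi_S)$. The pair $(0,W^*)$ is balanced. Indeed, the first condition in \eqref{bal} follows by integration by parts, and \eqref{neutral} gives
$$
\int W^*\cdot\partial_s\bar\rho\,dy
=\frac12\Big(\sum_{S_-}\kappa_k^{-1}-\sum_{S_+}\kappa_k^{-1}\Big)\int\big(|D\Phi|^2+|\Phi|^2\big)\,dy=0 .
$$

We treat the single groups first and the transitions afterwards. For a single group let $G'=0$. For a transition let $G'$ be the sum of the forms already assigned to the groups in $S$. The pair $(-\cV(G'),W^*-\cW(G'))$ is balanced. For a transition it satisfies the other hypotheses of Lemma \ref{lem-real}, by \eqref{static} for single groups and the scaling $y\mapsto\kappa_ky$. The lemma gives $H$ such that $G'+H$ satisfies \eqref{static}.

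It remains to restore ellipticity. Choose $r_0$ so that $G'+H$ is the zero quadratic form at $\bar\rho(s,y)$ for $|y|\ge r_0$. Choose a nonnegative $\chi\in C_0^\infty(E_S\setminus\{0\})$ with $\chi(\bar\rho(s,y))=1$ for $|y|\le r_0$. With $\sfs,\sfy,\Theta$ as in the proof of the lemma, let
$$
\Pi=\chi\,\sfs(1-\sfs)\Big(|P-\Theta\,D_y\bar\rho(\sfs,\sfy)|^2+\sum_{k\in S}|J_k-\Theta\kappa_k\ip{\rho_k}|^2\Big),
$$
where $P\in E_S^3$. For a single group we omit the factor $\sfs(1-\sfs)$. This nonnegative form belongs to the family, and $\cV(\Pi)=0$, $\cW(\Pi)=0$.

Consider the compact set of pairs $(w,p)$ with $|p|=1$ and $\rho(w)=\bar\rho(s,y)$, $|y|\le r_0$. We claim that $F_{G'+H}>0$ at the points of this set where $\Pi=0$. If the family is a transition and $s\in\{0,1\}$, then $H=0$, and the claim follows from the case of single groups. Otherwise $\Pi=0$ means that
$$
(P,J)=\Theta\,\big(D_y\bar\rho,(\kappa_k\ip{\bar\rho_k})_k\big).
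$$
Then $G'+H=\Theta^2\cV(G'+H)=0$, so $F_{G'+H}=1/2$. This proves the claim.

By compactness, $F_{G'+H}+N\Pi>0$ on the whole set when $N$ is large. For $|y|\ge r_0$, and at $w=0$, this integrand is at least $\frac12|p|^2$. We assign $H+N\Pi$ to the family. By Remark \ref{rem-dec}, the sum of the ten assigned forms has the stated properties.
\end{proof}

For later use, let $Z_k$ be the form given by Lemma \ref{lem-real} for the single group $k$ and the pair $(c,0)$. Adding a constant multiple of $Z_k$ changes the energy of a line but leaves it stationary. Write $Z_\beta=\partial_{P_\beta}Z_k^\kappa(\bar\rho,D_y\bar\rho)$, which has compact support in $y$. Since $\cW(Z_k)=0$, we have $D_\beta(Z_\beta\cdot D_\alpha\bar\rho)=D_\alpha c$. Hence, for every smooth function $a(y)$,
\begin{equation}\label{Zid}
\cE_{aZ_k^\kappa}[\bar\rho]=-D_\beta a\,Z_\beta,\qquad
\int D_\beta a\,Z_\beta\cdot D_\alpha\bar\rho\,dy=\int c\,D_\alpha a\,dy .
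\end{equation}

\subsection{Proof of Theorem \ref{thm1}}
Let the first group of $u_m$ be $\Phi(mx')e^{imx^4}$, and let the other groups be zero. By \eqref{red} and \eqref{static}, $\cE_{F_{G^0}}[u_m]=0$. We have $\int_{B_1}|Du_m|^2\le N/m$. Moreover, $u_m(\pi e_4/m)=-u_m(0)$ and $|u_m(0)|\ge1$. Since $\rho(u_m)\in\cK$, Proposition \ref{prop-base} and Remark \ref{rem-red} finish the proof. \qed

\section{Slowly moving lines: Parabolic case}\label{sec-par}

Throughout this section $\ep>0$ is small and $\omega=\ep^{-4}$. We perturb $G^0$ by $O(\ep)$ so that lines move and transitions take place, up to errors smaller than every power of $\ep$.

\subsection{Formal solutions}
Fix a family. Let $\sigma(s,X)\in\bR$ and $\xi(s,X)\in\bR^3$ be smooth on $[0,1]\times\bT^3$. Let $\psi(s,X,y)\in E_S$ be smooth in $(s,X)$ with values in the Schwartz class in $y$. For a single group there is no $\sigma$. Given a solution of
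\begin{equation}\label{ode}
\dot s=\omega^2s(1-s)\sigma(s,X),\qquad \dot X=\omega\,\xi(s,X),
\end{equation}
lift $X$ to $\bR^3$ and set
\begin{equation}\label{ansatz}
w_k=\big(\sqrt{1-s}\,\psi_-+\sqrt s\,\psi_+\big)_k\,e^{i\omega\kappa_kx^4},\qquad y=\omega(x'-X).
\end{equation}
By \eqref{red},
\begin{equation}\label{res}
\big(w_t+\cE_{F_G}[w]\big)_k=\omega^2\big(\sqrt{1-s}\,R_-+\sqrt s\,R_+\big)_k\,e^{i\omega\kappa_kx^4},
\end{equation}
where the residual $R(s,X,y)$ is
\begin{align*}
R={}&s(1-s)\sigma\,\partial_s\psi+\xi\cdot(\ep^4D_X-D_y)\psi+\frac\sigma2\big((1-s)\psi_+-s\psi_-\big)\\
&+(\kappa^2-\Delta_y)\psi+2\psi\,\cE_{G^\kappa}\big[(1-s)\psi_-^2+s\psi_+^2\big].
\end{align*}
The coefficients of $G^\kappa$ are evaluated at $x'=X+\ep^4y$.

We take $(\psi,\sigma,\xi,G)$ to be formal power series in $\ep$ with constant terms $(\Phi_S,0,0,G^0)$. Each coefficient of $G$ is to vanish near $\rho=0$. Taylor expansion turns $R$ into a formal series with Schwartz coefficients. Its constant term is zero by \eqref{static}. We speak of a {\em formal solution} if all its coefficients vanish.

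For an $E_S$-valued Schwartz function $R$ define
\begin{align*}
\Lambda_0(R)&=\int(R_+\cdot\Phi_+-R_-\cdot\Phi_-)\,dy,\\
\Lambda_\alpha(R)&=\int\big((1-s)R_-\cdot D_\alpha\Phi_-+sR_+\cdot D_\alpha\Phi_+\big)\,dy,\quad\alpha=1,2,3 .
\end{align*}
For a single group $\Lambda_0$ is omitted. Note that
\begin{equation}\label{LamW}
\Lambda_0(2\Phi_SW)=2\int W\cdot\partial_s\bar\rho\,dy,\qquad
\Lambda_\alpha(2\Phi_SW)=\int W\cdot D_\alpha\bar\rho\,dy .
\end{equation}
The matrix $\Gamma_{\alpha\beta}=\Lambda_\alpha(D_\beta\Phi_S)$ is positive definite, and the number $\Gamma_0=s\|\Phi_-\|_{L_2}^2+(1-s)\|\Phi_+\|_{L_2}^2$ is positive for a transition.

\begin{lemma}\label{lem-step}
Suppose that $R=\ep^lR^{(l)}+O(\ep^{l+1})$ with $l\ge1$. For a transition, suppose that $R^{(l)}$ vanishes at the ends. Then one can add terms $\ep^l(\hat\psi,\hat\sigma,\hat\xi,\hat H)$ so that the new residual is $O(\ep^{l+1})$. Here $\hat H$ belongs to the family, and
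\begin{equation}\label{hats}
\hat\sigma=-2\Gamma_0^{-1}\Lambda_0(R^{(l)}),\qquad
\Gamma_{\alpha\beta}\hat\xi^\beta=\Lambda_\alpha(R^{(l)}).
\end{equation}
For a transition, $\hat\psi$ vanishes at the ends, and $\hat\xi=0$ for $s=0,1$.
\end{lemma}

\begin{proof}
The new coefficient of $\ep^l$ is $R'+\cL\hat\psi+2\Phi_S\,\cW(\hat H(X,\cdot))$, where
$$
R'=R^{(l)}-\hat\xi\cdot D_y\Phi_S+\frac{\hat\sigma}2\big((1-s)\Phi_+-s\Phi_-\big).
$$
Here $\cL$ is the linearization in $\psi$ of the last two terms of $R$ at $(\Phi_S,G^0)$. Since $\int\Phi_\pm\cdot D_\alpha\Phi_\pm=0$, the choice \eqref{hats} gives $\Lambda_0(R')=\Lambda_\alpha(R')=0$.

The function $\cL\hat\psi-(\kappa^2-\Delta)\hat\psi$ is supported in a fixed ball, because $G^0$ vanishes near $\rho=0$. Thus, if we put $\hat\psi=-(\kappa^2-\Delta)^{-1}R'$, then $R''=R'+\cL\hat\psi$ has compact support.

We claim that all the functionals $\Lambda$ vanish on $\cL\hat\psi$. For a transition it suffices, by continuity, to consider $0<s<1$. Let $U$ denote multiplication by $\sqrt{1-s}$ on $E_{S_-}$ and by $\sqrt s$ on $E_{S_+}$. Then $U\cL U^{-1}$ is the second variation at $\phi=U\Phi_S$ of
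$$
\int\Big(\tfrac12|D\phi|^2+\tfrac12|\kappa\phi|^2+(G^0)^\kappa\big(\phi^2,D(\phi^2)\big)\Big)\,dy .
$$
It is therefore symmetric. By \eqref{static} it annihilates $D_\alpha(U\Phi_S)$ and $\partial_s(U\Phi_S)$. The inner products of $U\cL\hat\psi$ with these functions are $\Lambda_\alpha(\cL\hat\psi)$ and $\frac12\Lambda_0(\cL\hat\psi)$. This proves the claim. For a single group the same argument applies with $U=1$.

By the claim and \eqref{LamW}, the pair $(0,-R''/(2\Phi_S))$ is balanced for every $X$.

For a transition we check the ends. At $s=0$ we have $R^{(l)}_-=0$, hence $\hat\xi=0$, $R'_-=0$ and $\hat\psi_-=0$. At $s=0$ the function $(\cL\hat\psi)_-$ depends only on $\hat\psi_-$, so $R''_-=0$. The end $s=1$ is the same.

Now apply Lemma \ref{lem-real} to this pair, with $X$ as a parameter, and replace $X$ by $x'$. This gives $\hat H$.
\end{proof}

We attach to each group $k$ a function $\lambda_k\in C^\infty(\bT^3)$, called its {\em level}. We always take $\lambda_2=\lambda_3$ constant. For a transition, $\lambda_\pm$ denotes the level of the groups in $S_\pm$.

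\begin{proposition}\label{prop-formal}
{\rm(i)} Each single group $k$ has a formal solution in which the summand of $G^0$ belonging to $k$ is perturbed by $\ep\lambda_kZ_k+O(\ep^5)$, and
$$
\psi=\Phi+O(\ep^5),\qquad \xi=-\ep^5\Gamma^{-1}D\lambda_k(X)+O(\ep^6).
$$
If $\lambda_k$ is constant, the perturbation is exactly $\ep\lambda_kZ_k$, and $\psi=\Phi$, $\xi=0$.

{\rm(ii)} Each transition has a formal solution in which $G$ is the sum of the forms from {\rm(i)} for $k\in S$ and of a series of forms belonging to the transition. The series $(\psi_-,\xi)|_{s=0}$ and $(\psi_+,\xi)|_{s=1}$ are those from {\rm(i)}. For $S_+=\{2,3\}$ this means $(\Phi_+,0)$. Finally,
\begin{equation}\label{sigma}
\sigma=4\ep\,\Gamma_0^{-1}\big(\lambda_-(X)-\lambda_+(X)\big)+O(\ep^2).
\end{equation}
\end{proposition}

\begin{proof}
(i) Start with $\psi=\Phi$, $\xi=0$ and the perturbation $\ep\lambda_k(x')Z_k$. By \eqref{Zid},
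$$
R=-2\ep^5\Phi\,(D_\beta\lambda_k)(X+\ep^4y)\,Z_\beta,\qquad
\Lambda_\alpha(R^{(5)})=-D_\alpha\lambda_k(X).
$$
If $\lambda_k$ is constant, we are done. Otherwise apply Lemma \ref{lem-step} for $l=5,6,\dots$.

(ii) Start with $\sigma=0$, with $\psi_\pm$ equal to the series from (i), and with $\xi$ equal to the linear interpolation in $s$ of the two series from (i). Define
$$
v(s,X)=(1-s)\lambda_-(X)+s\lambda_+(X)-\sum_{k\in S}\lambda_k(X)\int\cV(Z_k)\,dy,
$$
where $\cV$ refers to the transition. At an end where the group $k$ is present, $\cV(Z_k)=\kappa_k^2c(\kappa_ky)$. At the other end $\cV(Z_k)=0$. Thus $v=0$ for $s=0,1$, by \eqref{neutral}. Add to $G^0$ the perturbations from (i) and the form
$$
\ep\,\chi(\rho)\,v(\sfs,x')\,c(\sfy)\,\Theta^2,
$$
where $\chi$ is the cut-off function from the proof of Lemma \ref{lem-real} for the ball $B_1$. This form belongs to the transition.

Let $G^{(1)}$ be the coefficient of $\ep$ in $G$, frozen at $x'=X$. Then $R^{(1)}=2\Phi_S\cW(G^{(1)})$ and $\int\cV(G^{(1)})=(1-s)\lambda_-+s\lambda_+$. By \eqref{bal} and \eqref{LamW},
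$$
\Lambda_0(R^{(1)})=2(\lambda_+-\lambda_-).
$$

The series $R_-|_{s=0}$ and $R_+|_{s=1}$ are the residuals from (i), rescaled in the case $S_+=\{2,3\}$. Hence they vanish. The corrections in Lemma \ref{lem-step} do not change these two series. We can therefore apply that lemma for $l=1,2,\dots$. The first step gives \eqref{sigma}.
\end{proof}

\subsection{Approximate solutions}
Only finitely many formal series will be used. We sum them by Borel's method: $\sum_l\ep^la_l$ is replaced by $\sum_l\ep^l\chi_0(\ep/\delta_l)a_l$. Here $\chi_0$ is a cut-off function equal to $1$ near $0$, and $\delta_l\to0$ so fast that each sum has the given expansion in every seminorm. We use the same $\delta_l$ for all the series.

For small $\ep$, the identities at the ends in Proposition \ref{prop-formal} then hold exactly. So do the statements about constant levels, and each summand still belongs to its family. The coefficients of $G-G^0$ are $O(\ep)$ with all derivatives.

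Moreover, $R$ and all its derivatives are $O(\ep^K)$ for every $K$, uniformly in $(s,X,y)$. Indeed, truncating the series at order $K$ changes $R$ by $O(\ep^K)$. For the truncated series the last term of $R$ is supported in a fixed ball, so Taylor's formula applies to it. The other terms are polynomials in $\ep$ with Schwartz coefficients.

A function of $(t,x)$ depending on $\ep$ is {\em negligible} if it and each of its derivatives are uniformly $O(\ep^K)$ for every $K$. We call $w$ an {\em approximate solution} if it is uniformly bounded, each of its derivatives is bounded by a power of $1/\ep$, and $w_t+\cE_{F_G}[w]$ is negligible. This property is preserved when a negligible function is added to $w$. By \eqref{res}, the maps \eqref{ansatz} are approximate solutions, uniformly in the trajectory. Here we use
$$
\frac d{dt}\sqrt s=\frac{\omega^2}2(1-s)\sigma\sqrt s,\qquad
\frac d{dt}\sqrt{1-s}=-\frac{\omega^2}2s\sigma\sqrt{1-s}.
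$$

From now on $\omega$ is an integer, and we multiply \eqref{ansatz} by $\eta(\ep^2y)$. This is a negligible change. The result is supported in $|x'-X(t)|\le\ep^2$, and we regard it as a map on $\bT^4$. For a single group $k$ we call it a {\em line of type $k$} with parameter $\ep$ and center $X(t)$. Its center satisfies
\begin{equation}\label{speed}
\dot X=-\ep\,\Gamma^{-1}D\lambda_k(X)+O(\ep^2).
\end{equation}
If $\lambda_k$ is constant, the line is at rest and does not depend on the value of $\lambda_k$. A line of type $23$ with parameter $\ep$ is the sum of two lines, of types $2$ and $3$, with a common center and parameter $2^{-1/4}\ep$.

\begin{lemma}\label{lem-conv}
Consider a transition with $\lambda_->\lambda_+$ on $\bT^3$, and let $\ep$ be small. Let a time $t_1$ and a line of type $S_-$ be given, and let $X_1$ be its center at time $t_1$. Then there are $t_2\le t_1+N\ep^6$ and an approximate solution which equals the given line for $t\le t_1$ and equals a line of type $S_+$ for $t\ge t_2$.

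On $[t_1,t_2]$ this solution involves only the groups in $S$ and is supported in $|x'-X_1|\le2\ep^2$. At time $t_2$ the center of the new line is within $\ep^2$ of $X_1$. At all times
\begin{equation}\label{bounds}
\dist\big(\rho(w),\cK_{S_-\to S_+}\big)\le N\ep,\qquad \int_{\bT^4}|Dw|^2\,dx\le N\ep^4 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\log(s/(1-s))$, and solve \eqref{ode} with $X(t_1)=X_1$ and $\ell(t_1)=-1/\ep$. By \eqref{sigma},
$$
N^{-1}\ep^{-7}\le\dot\ell=\omega^2\sigma\le N\ep^{-7}.
$$
Thus $\ell(t_2)=1/\ep$ at a time $t_2$ for which $t_2-t_1$ is comparable to $\ep^6$. Since $\xi=O(\ep)$, we have $|X-X_1|\le N\ep^3$ on $[t_1,t_2]$.

On $[t_1,t_1+\ep^8]$ we have $s\le2e^{-1/\ep}$, so $\sqrt s$ is negligible. In the variable $\omega^2t$ this interval has length one, and \eqref{ode} has uniformly smooth coefficients. By Gronwall's inequality and Proposition \ref{prop-formal}(ii), $X$ differs negligibly from the center of the given line on this interval. Hence the cut-off map \eqref{ansatz} differs negligibly from the given line there. Likewise, on $[t_2-\ep^8,t_2]$ it differs negligibly from the line of type $S_+$ which has center $X(t_2)$ at time $t_2$.

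Join the three maps on these two intervals by cut-off functions in $t$ at scale $\ep^8$. The bounds \eqref{bounds} follow because $\psi=\Phi_S+O(\ep)$ in the Schwartz class.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec-proof}

We first construct a solution of a system with time-dependent coefficients and a forcing term. We then remove both.

\medskip\noindent{\em Step 1: the forms.}
Let $G^{\rm s}(\ep)$ be obtained from $G^0$ by Proposition \ref{prop-formal} for the transition $1\to23$, with the levels
$$
\lambda_1=1,\qquad\lambda_2=\lambda_3=2^{-1/8}.
$$
For $\alpha=1,2,3$, let $G^\alpha(\ep)$ be obtained in the same way for the other four transitions, with the levels
$$
\lambda_1=1<\lambda_4,\lambda_5<2^{1/8}=\lambda_2=\lambda_3,\qquad
-D\lambda_4=D\lambda_5=\delta\,\Gamma e_\alpha\ \text{ on }[0,\pi]^3 .
$$
Here $\Gamma$ is the matrix for a single group. Such $\lambda_4,\lambda_5\in C^\infty(\bT^3)$ exist for a small fixed $\delta>0$. In both cases the summands of $G^0$ which are not involved are left unchanged.

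Put $\ep_m=2^{-m/4}$, which corresponds to $\omega=2^m$. Since $2^{-1/8}\ep_m=2^{1/8}\ep_{m+1}$,
\begin{equation}\label{match}
\begin{aligned}
G^{\rm s}(\ep_m)&=G^\alpha(\ep_{m+1})&&\text{if only the groups $2$ and $3$ are nonzero},\\
G^\alpha(\ep_{m})&=G^{\rm s}(\ep_{m})&&\text{if only the group $1$ is nonzero}.
\end{aligned}
\end{equation}

Let $m_0$ be large. Let $I_m$, $m\ge m_0$, be consecutive intervals of length $m^{-2}$ starting from $t=0$. Their union is $[0,T)$ with $T\le1$. Let $\alpha(m)$ run cyclically through $1,2,3$.

Define $G(t)=G^{\rm s}(\ep_m)$ on the second quarter of $I_m$, and $G(t)=G^{\alpha(m)}(\ep_{m+1})$ on the fourth quarter. On the first and third quarters, pass from the preceding form to the following one by a convex combination, using a rescaled copy of a fixed smooth step function of $t$. For all times before the second quarter of $I_{m_0}$ let $G(t)=G^{\rm s}(\ep_{m_0})$. For $t\ge T$ let $G(t)=G^0$.

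On $I_m$, the derivatives of order $j$ of the coefficients of $G(t)-G^0$ are $O(m^{2j}\ep_m)$. Hence $G(t)$ is smooth in all variables for $t\in\bR$. We write $F(t,\cdot)=F_{G(t)}$.

\medskip\noindent{\em Step 2: the cascade.}
Let $\cP_0$ consist of the cube $[0,\pi]^3$. Obtain $\cP_{m+1}$ by halving each box of $\cP_m$ in the direction $e_{\alpha(m)}$. Then $\cP_m$ has $2^m$ boxes, with sides comparable to $2^{-m/3}=\ep_m^{4/3}$.

We construct $w$ by induction so that the following holds. On the first quarter of $I_m$, the map $w$ is a sum of $2^m$ resting lines of type $1$ with parameter $\ep_m$. There is one line in each box of $\cP_m$, and its center is within $\ep_m^{3/2}$ of the center of the box. For $m=m_0$ we put the lines exactly at the centers of the boxes.

Fix a box of $\cP_m$ and write $\alpha=\alpha(m)$. At the start of the second quarter, apply Lemma \ref{lem-conv} with $1\to23$. This produces two resting lines, of types $2$ and $3$, with parameter $\ep_{m+1}$. Keep them unchanged until the fourth quarter begins.

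At that time, apply Lemma \ref{lem-conv} with $2\to4$ to one line and with $3\to5$ to the other. By Remark \ref{rem-dec}, the sum of the two maps is an approximate solution, although their supports overlap. By \eqref{speed}, the new lines move with velocities $\pm\delta\ep_{m+1}e_\alpha+O(\ep_m^2)$. Within time $N\ep_m^{1/3}$, the $\alpha$th coordinate of each center reaches that of the center of the corresponding half-box. At that moment apply Lemma \ref{lem-conv} to that line, with $4\to1$ or $5\to1$.

During these last two transitions the lines are at least $N^{-1}\ep_m^{4/3}$ apart, so their supports are disjoint. All supports stay inside the box. Since $\ep_m^{1/3}\ll m^{-2}$, each operation ends within its quarter if $m_0$ is large.

At the end of $I_m$, the $\alpha$th coordinate of each new line is within $N\ep_m^2$ of that of the center of its box in $\cP_{m+1}$. Its other two coordinates differ from those of the parent line by at most $N\ep_m^2$. Each coordinate is reset in this way once in every three steps. So the total error is at most $N\ep_m^2\le\ep_{m+1}^{3/2}$. This completes the induction.

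Extend $w$ to $t<0$ independently of $t$. The form $G(t)$ changes only while $w$ consists of resting lines of type $1$, or of types $2$ and $3$. By \eqref{match}, these changes do not affect $\cE_{F(t,\cdot)}[w]$, and
\begin{equation}\label{Ft}
(\partial_tF)(t,x,w,Dw)=0\quad\text{for } t<T .
\end{equation}
Here $\partial_tF$ is the derivative with respect to the explicit time variable.

Set $f=w_t+\cE_{F(t,\cdot)}[w]$ and $g=f_t\cdot w$. On $I_m$ both functions are negligible with respect to $\ep_m$. Extended by zero for $t\ge T$, they are smooth on $\bR\times\bT^4$. Their $C^j$ norms tend to zero as $m_0\to\infty$, for each $j$.

Each $w_k$ is a real vector function of $(t,x')$ times $e^{i\omega_kx^4}$. The frequency $\omega_k$ is changed only during time intervals on which $w_k\equiv0$. By \eqref{red}, $f_k$ has the same structure. Therefore $f\cdot w$ and $g$ do not depend on $x^4$.

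\medskip\noindent{\em Step 3: removing the time dependence and the forcing.}
Let $\bar g(t)$ be the mean of $g(t,\cdot)$ over $\bT^3$. Put
$$
a(t)=\int_0^t\bar g(t')\,dt',\qquad b(t,\cdot)=D'\Delta^{-1}(\bar g-g).
$$
These functions are smooth, they are uniformly small for large $m_0$, and
\begin{equation}\label{clock}
\dot a-g-\Div b=0 .
\end{equation}

Introduce one more unknown $z=e^{-\tau+i\vartheta}\in\bC\setminus\{0\}$. Then $\tau=-\log|z|$ is a smooth function of $z$. The expressions $D\tau=-\operatorname{Re}(Dz/z)$ and $D\vartheta=\operatorname{Im}(Dz/z)$ are linear in $Dz$. Hence
\begin{align*}
\hat F={}&\tfrac12|Dz|^2+F(\tau,x,w,Dw)\\
&+\big(a(\tau)-f(\tau,x)\cdot w\big)(D_4\vartheta)^2+\big(b(\tau,x')\cdot D'\tau\big)D_4\vartheta
\end{align*}
is an integrand for the unknown $(z,w)$, and it does not depend on $t$.

Take $z=e^{-t+ix^4}$. Then $z_t=\Delta z$, $\tau=t$, $D'\tau=0$ and $D_4\vartheta=1$. At $(z,w)$, the first variation of $\int(\hat F-\frac12|Dz|^2)\,dx$ is
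$$
\int\Big(\big(\cE_{F(t,\cdot)}[w]-f\big)\cdot\delta w
+(\partial_tF+\dot a-g-\Div b)\,\delta\tau
+2(a-f\cdot w)\,D_4\delta\vartheta\Big)\,dx .
$$
The first term equals $-w_t\cdot\delta w$. The second vanishes by \eqref{Ft} and \eqref{clock}. The third has zero integral, because $a-f\cdot w$ does not depend on $x^4$. Thus $\hat u=(z,w)$ is a bounded smooth solution of
$$
\hat u_t+\cE_{\hat F}[\hat u]=0\quad\text{in }[0,T)\times\bT^4 .
$$

By \eqref{bounds}, its values lie in the compact set
$$
\{(z,w):\ e^{-1}\le|z|\le1,\ \dist(\rho(w),\cK)\le N\ep_{m_0}\}.
$$
On this set the coefficients of $\hat F-\frac12|Dz|^2-F_{G^0}$ tend uniformly to zero as $m_0\to\infty$. By Proposition \ref{prop-base}, $\hat F$ is positive definite there for large $m_0$. We fix such an $m_0$.

\medskip\noindent{\em Step 4: blow-up.}
Let $x_0\in[0,\pi]^3\times\bT$ and $r\in(0,\sqrt T)$. For all large $m$ we have $I_m\subset(T-r^2,T)$, and at least $N^{-1}r^32^m$ boxes of $\cP_m$ lie in $B_{r/2}(x_0')$. On the first quarter of $I_m$, each of these boxes contains a ball of radius $2^{-m}$, with some center $X$, in which
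$$
w_1=\Phi\big(2^m(x'-X)\big)e^{i2^mx^4}.
$$
On $\{x'=X\}$ this function takes the values $\pm\Phi(0)$ at points $\pi2^{-m}$ apart. Hence the oscillation of $\hat u$ in $Q_r(T,x_0)$ is at least $2$. Moreover, $|D_4w_1|\ge N^{-1}2^m$ in each such ball. Therefore
$$
\int_{I_m}\int_{B_r(x_0)}|D\hat u|^q\,dx\,dt\ge N(q)^{-1}r^4m^{-2}2^{(q-2)m},
$$
which tends to infinity for $q>2$. This proves \eqref{blow} for these $x_0$.

By \eqref{bounds}, at any time in $I_m$ the Dirichlet energy of $w$ over each box of $\cP_m$ is at most $N2^{-m}$. Each box has volume $\pi^32^{-m}$, and the diameters tend to zero. Since $|Dz|\le1$, we obtain \eqref{noconc} for $\hat u$ at every $x_0\in\bT^4$.

Finally, let $u$ have as its components the eight translates of $\hat u$ by the vectors of $\{0,\pi\}^3\times\{0\}$. Take as integrand the sum of the corresponding translates of $\hat F$. Then \eqref{blow} holds at every point of $\bT^4$. Remark \ref{rem-red} completes the proof. \qed

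\section{Weak limits of smooth solutions}\label{sec-weak}

To prove Theorem \ref{thm3} we let a lattice of lines act as sinks for an additional scalar unknown $v$.

\begin{proof}[Proof of Theorem \ref{thm3}]
We use only the first group. Thus $w\in\bC^8$, and $G^0$ is restricted accordingly. For large $m$ let $\omega=8^m$. With sums over $X\in2\pi2^{-m}\bZ^3$, set
$$
w_m=e^{i\omega x^4}\sum_X\Phi\big(\omega(x'-X)\big)\,\eta\big(2^m(x'-X)\big),\qquad
g_m=\sum_X\omega^2c\big(\omega(x'-X)\big).
$$
The mean of $g_m$ over $\bT^3$ is $\theta=(2\pi)^{-3}$. Let $\mathcal G$ be the Green function of $\bT^3$ with zero mean, so that $\Delta\mathcal G+\theta$ is the Dirac mass at the origin. Put
$$
h_m(x')=4^{-m}\int\mathcal G(2^mx'-4^{-m}y)\,c(y)\,dy .
$$
Then $\Delta h_m=g_m-\theta$. The function $h_m$ is even, has zero mean, and is periodic with respect to the lattice.

Since $\mathcal G+1/(4\pi|x'|)$ is smooth near the origin, we have $|h_m|\le N$. For the same reason, $\tilde h_m(y)=h_m(y/\omega)$ differs from the Newtonian potential $\tilde h_\infty$ of $c$ by $O(4^{-m})$, with all derivatives, on bounded sets. Also $\int|Dh_m|^2=-\int h_mg_m\le N$. By Poincar\'e's inequality on the period cells, $h_m\to0$ in $L_2$.

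For $m\le\infty$, the pair $(0,D_\beta\tilde h_m\,Z_\beta)$ is balanced. This follows from \eqref{Zid}, because $c$ and $\tilde h_m$ are even. Let $H_m$ be the corresponding forms from Lemma \ref{lem-real}. They vanish in a fixed neighborhood of $\rho=0$, and $H_m-H_\infty=O(4^{-m})$ with all derivatives.

For a small $\delta>0$ let $v_m=\delta(h_m-\theta t)$ and
$$
F_m=\tfrac12|Dv|^2+F_{G^0}+\delta vZ_1+\delta^2H_m .
$$
For large $m$, all the forms vanish near $\rho(w_m)$ wherever the cut-off differs from $1$. Thus $Z_1$ equals $g_m$ along $w_m$, and the equation for $v$ holds:
$$
\partial_tv_m-\Delta v_m+\delta g_m=0 .
$$
By \eqref{red}, \eqref{static} and \eqref{Zid}, the equation for $w$ holds where the cut-off equals $1$. Elsewhere its residual is $-\Delta w_m$. Hence the residual is a function $f_m(x)$ which is $O(2^{-Km})$ for every $K$, with all derivatives. The product $f_m\cdot w_m$ does not depend on $x^4$.

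We now combine the $F_m$ into one integrand. Choose functions $\beta_m\in C_0^\infty(\bR)$ with disjoint supports, such that $\beta_m=1$ near $1/m$ and the $j$th derivative of $\beta_m$ is $O(m^{2j})$. With $z$ and $\vartheta$ as in Section \ref{sec-proof}, and one more scalar unknown $\nu$, put
\begin{align*}
F={}&\tfrac12|Dz|^2+\tfrac12|D\nu|^2+F_\infty\\
&+\sum_{m\ge m_0}\beta_m(\nu)\Big(\delta^2(H_m-H_\infty)-(f_m(x)\cdot w)(D_4\vartheta)^2\Big).
\end{align*}
The series converges with all derivatives. The maps
$$
u_m=(z,\nu,v,w)=\big(e^{-t+ix^4},\,1/m,\,v_m,\,w_m\big),\qquad m\ge m_0,
$$
solve the gradient flow of $F$. Indeed, $F$ is independent of $\nu$ near $\nu=1/m$. The last term cancels $f_m$ in the equation for $w$. As in Step 3 of Section \ref{sec-proof}, it does not affect the equation for $z$.

For small $\delta$ and large $m_0$, the integrand $F$ is positive definite on the closure of the union of the sets $u_m([0,1]\times\bT^4)$. So Remark \ref{rem-red} applies. The stated bounds hold, since $\int|Dw_m|^2\le N8^m/\omega=N$.

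Finally, $u_m\to u=(e^{-t+ix^4},0,-\delta\theta t,0)$ in $L_2$. As $Z_1$ vanishes near $w=0$, the $v$-component of $u_t+\cE_F[u]$ equals $-\delta\theta\ne0$.
\end{proof}

\end{document}
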